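\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{example}[equation]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mf}{\mathfrak}
\newcommand{\g}{\mf{g}}
\newcommand{\p}{\mf{p}}
\newcommand{\h}{\mf{h}}
\newcommand{\m}{\mf{m}}
\newcommand{\gt}{\widetilde{\mf{g}}}
\newcommand{\Gt}{\widetilde{G}}
\newcommand{\vt}{\vartheta}
\newcommand{\dd}{\mathcal{D}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
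\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Db}{\mathfrak{Db}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\ty}{\mathsf}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Hamiltonian reduction and orbital integrals]{Quantum Hamiltonian Reduction and the Density of Orbital Integrals for Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\p$ be a complex symmetric space for the connected reductive group $G$. We prove that the radial parts map identifies the quantum Hamiltonian reduction $(\dd(\p)/\dd(\p)\tau(\g))^G$ with a spherical rational Cherednik algebra if and only if $\p$ has no summand of type $\ty{FII}$ or $\ty{EIX}$.

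We then show that the same condition is necessary and sufficient for the regular orbital integrals to span a dense subspace of the invariant distributions, both on $\p$ and on the ambient group. For real symmetric spaces we prove density whenever the spherical algebra is simple.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Unless we say otherwise, groups and varieties are defined over $\C$. Let $\Gt$ be a connected reductive group with an involution $\vt$, let $G$ be the identity component of $\Gt^{\vt}$, and write $\gt=\g\oplus\p$ for the eigenspace decomposition of $\gt=\mathrm{Lie}(\Gt)$. The $G$-module $\p$ is called a \emph{symmetric space}.

Two theorems allow one to study invariant distributions on a reductive Lie algebra by means of its Cartan subalgebras. The first is algebraic. An invariant differential operator that kills the invariant polynomials lies in the left ideal generated by the adjoint vector fields \cite{LS1}, and this explains Harish-Chandra's result \cite{HC} that it kills every invariant distribution. The second is analytic. The regular orbital integrals span a dense subspace of the invariant distributions; see \cite{Bo}.

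Both statements make sense for any symmetric space, and the aim of this paper is to decide when they are true. For complex symmetric spaces we show that they are equivalent, and that they fail for exactly two irreducible spaces.

\subsection*{The kernel of the radial parts map}

Let $\dd=\dd(\p)$ be the ring of differential operators on $\p$ and let $\tau\colon\g\to\dd$ be the differential of the action. Bellamy, Levasseur, Nevins and Stafford \cite{BLNS} showed that the action of $\dd^G$ on $\C[\p]^G$ defines a surjective \emph{radial parts map}
\[
\rad\colon \dd^G\longrightarrow A_\kappa
\]
onto the spherical subalgebra of a rational Cherednik algebra for the little Weyl group. They point out that it is much harder to decide whether $\ker(\rad)$ equals $(\dd\tau(\g))^G$. Extending \cite{LS2}, they prove this equality when $A_\kappa$ is simple. The spaces for which $A_\kappa$ is simple are called \emph{robust}, and are listed in \cite[Appendix~B]{BLNS}. Our first theorem settles the general case.

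\begin{theorem}\label{thm:kernel}
{\rm(Sections~\ref{sec:classical}--\ref{sec:failure}.)}
One has $\ker(\rad)=(\dd\tau(\g))^G$, so that $\rad$ induces an isomorphism $(\dd/\dd\tau(\g))^G\cong A_\kappa$, if and only if $(\gt,\g)$ has no factor of type
\[
\ty{FII}=(\mf f_4,\mf{so}_9)\qquad\text{or}\qquad \ty{EIX}=(\mf e_8,\mf e_7\times\mf{sl}_2).
\]
\end{theorem}

\subsection*{Orbital integrals}

Consider the action of $G$ on $\p$, the action of $G\times G$ on $\Gt$, or a real form of either. An orbit is \emph{regular} if it is closed and of maximal dimension. Such an orbit carries an invariant measure, called a \emph{regular orbital integral}. A compactly supported smooth function is \emph{negligible} if all its regular orbital integrals vanish. We say that \emph{density holds} if every invariant distribution vanishes on every negligible function. By the Hahn--Banach theorem, this means that the regular orbital integrals span a weakly dense subspace of the invariant distributions.

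This is the density principle of Rader and Rallis \cite{RR}, who studied it for $p$-adic symmetric spaces of rank one and found that it can fail. It asserts that a test function is determined, as far as invariant distributions can tell, by its regular orbital integrals. These are the quantities that one matches when comparing relative trace formulas.

\begin{theorem}\label{thm:complex}
{\rm(Section~\ref{sec:complex}.)}
For a complex symmetric pair the following are equivalent:
\begin{enumerate}
\item density holds for the action of $G$ on $\p$;
\item density holds for the action of $G\times G$ on $\Gt$;
\item $(\gt,\g)$ has no factor of type $\ty{FII}$ or $\ty{EIX}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:real}
{\rm(Section~\ref{sec:real}.)}
Suppose that $(\Gt,\vt)$ is defined over $\R$ and that $\p$ is robust. If $H$ is any open subgroup of $\Gt^\vt(\R)$, then density holds for $H$ acting on $\p(\R)$ and for $H\times H$ acting on $\Gt(\R)$.
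\end{theorem}

Theorem~\ref{thm:real} applies, for example, to all real forms of $(GL_{2n},GL_n\times GL_n)$. We do not classify the non-robust real spaces for which density holds. Example~\ref{ex:real} shows that the answer there is not determined by the complexification.

\subsection*{Related work and the proofs}

Li, Xiao and Yu \cite{LXY} recently proved the regularity conjecture of Aizenbud and Gourevitch \cite{AG} over $\C$, and with it van Dijk's conjecture; see also \cite{Ge}. They show that bi-invariant distributions are fixed by $g\mapsto\vt(g)^{-1}$. This map fixes each regular orbital integral, so density is a stronger property, and by Theorem~\ref{thm:complex} it is strictly stronger. Their proof also uses the moment map for classical pairs, and homogeneity and slices in types $\ty{EIII}$ and $\ty{EVII}$.

For classical pairs we deduce Theorem~\ref{thm:kernel} from the reducedness of the ring of invariants of the commuting scheme. Outside type $\ty{DIII}$ this reducedness is due to Nadimpalli and Pattanayak \cite{NP}, and the method goes back to \cite{Va,CN}. For exceptional pairs we combine Sekiguchi's weight estimate \cite{Se} and the reduction to distinguished orbits from \cite{LS2} with a smoothness criterion. The classical reduction in type $\ty{FII}$ was already known to be non-reduced \cite{BLLT}. The failure in type $\ty{EIX}$ comes from a fifth transverse derivative along an orbit of dimension $94$.

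For density, we use the Weil representation to reduce the problem to dividing invariant distributions on the nilpotent cone by the invariant quadratic form. In the complex case, Kashiwara's conjugation functor \cite{Ka} and Theorem~\ref{thm:kernel} then allow us to carry out the division.

\section{Background on equivariant modules}\label{sec:background}

In this section we fix notation and prove three lemmas that are used throughout.

\begin{notation}
Let $\h\subset\p$ be a Cartan subspace and set $r=\dim\h$, $d=\dim\p$. A subscript $x\in\gt$ denotes a centraliser. We identify $\p$ with $\p^*$ by an invariant form that extends the Killing form. Its quadratic form $q$, its Laplacian $\Delta$ and the Euler operator $\eu$ give an $\mf{sl}_2$-triple $(q/2,\ \eu+d/2,\ -\Delta/2)$ in $\dd^G$. The ideal $\m=\C[\p]^G_+$ defines the nilpotent cone $\NN$. Set
\[
\KK=\{P\in\dd: P(\C[\p]^G)=0\},\qquad \MM=\dd/\dd\tau(\g),\qquad \LL=\KK/\dd\tau(\g).
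\]
Then $R=\MM^G$ is a ring, and $J=J(\p)=\LL^G$ is the kernel of $R\to A_\kappa$.
\end{notation}

Theorem~\ref{thm:kernel} describes when $J=0$. For a direct sum we have $R=R_1\otimes R_2$ and $J=J_1\otimes R_2+R_1\otimes J_2$, and $J=0$ when $G$ acts trivially. So it is enough to consider irreducible pairs. We need the following facts.

\begin{theorem}\label{thm:BLNS}
{\rm\cite[Theorems~1.3 and~1.4, Lemmas~2.4 and~9.7]{BLNS}}
\begin{enumerate}
\item $R/J\cong A_\kappa$, and this is a free $\C[\p]^G$-module on either side.
\item If $\p$ is robust, then $J=0$ and $R$ is simple.
\item $\LL$ vanishes on the union of the regular orbits.
\end{enumerate}
\end{theorem}

A $\dd$-module is \emph{equivariant} if the action of $\tau(\g)$ integrates to a rational action of $G$. The functor $M\mapsto M^G$ is exact on such modules. Let $\CC$ be the category of finitely generated equivariant modules supported on $\NN$. As $\NN$ has finitely many orbits \cite{KR}, the objects of $\CC$ are regular holonomic, and the simple ones are minimal extensions of connections with finite monodromy on the orbits \cite{Ho}.

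\begin{notation}
Embed $e\in\NN$ in an $\mf{sl}_2$-triple $(e,h,f)$ with $h\in\g$ and $f\in\p$. We write $V(j)$ for the $j$-eigenspace of $\ad h$ on $V$, and put $\mf c=\g_e(0)$. Let $n_1,n_2,\dots$ be the eigenvalues of $\ad h$ on $\p_e$, with multiplicity, and set
\[
s(e)=\sum_i(n_i+2).
\]
The element $e$ is \emph{distinguished} if $\p_e\subseteq\NN$; equivalently, if every $n_i>0$. It is \emph{even} if $\gt(1)=0$.
\end{notation}

Let $I\subset\C[\p\times\p]$ be the ideal generated by the symbols of $\tau(\g)$. These are the components of the moment map $(x,y)\mapsto[x,y]$.

\begin{lemma}\label{lem:symbols}
{\rm(1)} If restriction $(\C[\p\times\p]/I)^G\to\C[\h\times\h]$ is injective, then $J=0$.

{\rm(2)} Suppose that $e$ is even and that $y\in\p_e$ satisfies
\begin{equation}\label{eq:rank}
\dim[\g_e,y]\ \geq\ \dim\p_e-r.
\end{equation}
Then $(e,y)$ is not in the characteristic variety $\Ch\LL$.
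\end{lemma}

\begin{proof}
Let $C_0$ be the closure of $G\cdot(\h\times\h)$; it is irreducible of dimension $d+r$. If $P\in\KK$ has order $k$ and $p\in\C[\p]^G$, then the function $(\ad p)^k(P)$ kills $1$. So the symbol of $P$ vanishes at each $(x,d_xp)$. For regular $x$ the $d_xp$ fill the Cartan subspace $\p_x$. Hence $\mathrm{gr}\,\KK$ vanishes on $C_0$.

(1) By hypothesis, the symbol of any $P\in\KK^G$ lies in $I^G$. It is therefore the symbol of an element of $(\dd\tau(\g))^G$, and we conclude by induction on the order.

(2) We first recall why $(e,y)\in C_0$; compare \cite{SY}. For $t\neq0$ the element $e+tf$ is $\Gt$-conjugate to a multiple of $h$. Since $e$ is even, $\dim\gt_{e+tf}$ is independent of $t\in\C$. By \cite{KR}, so is $\dim\p_{e+tf}$, and these spaces form a vector bundle over $\C$. For $t\ne0$, a general element of $\p_{e+tf}$ is semisimple and so lies in a Cartan subspace with $e+tf$. Thus $(e,y)\in C_0$.

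The rank of the moment map at $(e,y)$ is $\dim G\cdot(e,y)$, which is at least $d-r$ by \eqref{eq:rank}. So the scheme defined by $I$ has a tangent space of dimension at most $\dim C_0$ at this point, and equals $C_0$ near it. Hence $\mathrm{gr}\,\KK/I$ vanishes near $(e,y)$, and so does its quotient $\mathrm{gr}\,\LL$.
\end{proof}

\subsection*{Restriction to a slice}

Let $S\subset\p$ be a smooth affine locally closed subvariety such that the action map $a\colon G\times S\to\p$ is smooth. If $M$ is equivariant, then $a^*M=\C[G]\boxtimes M_S$, where $M_S=\C[S]\otimes_{\C[\p]}M$ is the inverse image on $S$. An invariant $u\in M^G$ pulls back to $1\otimes u_S$, where $u_S$ is its image in $M_S$. Let $\FF$ be the module of vector fields on $S$ that lie in $\C[S]\tau(\g)$.

\begin{lemma}\label{lem:slice}
\begin{enumerate}
\item The functor $M\mapsto M_S$ is exact, and $\Supp M_S=S\cap\Supp M$. For $u\in M^G$ one has $(\dd u)_S=\dd(S)u_S$.
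\item $\MM_S=\dd(S)/\dd(S)\FF$, and $\LL_S$ consists of the classes of the operators that kill $\C[\p]^G|_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Locally in the \'etale topology, $a$ is a projection. This gives (1). It also shows that $a^*\MM$ is defined by the vector fields that $da$ sends into $\C[G\times S]\tau(\g)$. These are generated by $\FF$ and the vector fields along $G$, which gives the formula for $\MM_S$. Finally, on operators of a given order, $\LL$ is the common kernel of finitely many of the maps $\MM\to\C[\p]$, $1\mapsto p$, with $p$ invariant. Such a kernel commutes with flat pull-back.
\end{proof}

Our main example is the Slodowy slice $S=e+\p_f$. The vector field $\eu+\frac12\tau(h)$ is tangent to $S$, and in suitable linear coordinates centred at $e$ it restricts to
\[
\eu_S=\sum_i(1+n_i/2)\,z_i\partial_i .
\]
It generates an action of $\C^\times$ that contracts $S$ to $e$. So $a$ is smooth and $S\cap\overline{G\cdot e}=\{e\}$. If $u$ is invariant, then $(\eu\cdot u)_S=\eu_S\cdot u_S$. For a linear subspace $Z\subseteq S$ we write $\BB_Z$ for the simple $\dd(S)$-module generated by the delta function of $Z$.

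\begin{lemma}\label{lem:weight}
Let $L\in\CC$ be simple, with support $\overline{G\cdot e}$. Then $\eu$ is diagonalisable on $L^G$, with real eigenvalues at most $-s(e)/2$. If the eigenvalue $-s(e)/2$ occurs, then $\mf c$ acts on $\p_e$ with trace zero.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:slice}(1), $u\mapsto u_S$ embeds $L^G$ in the $\mf c$-invariants of $L_S$. By Kashiwara's equivalence, $L_S$ is a sum of copies of $\BB_{\{e\}}$. The largest eigenvalue of $\eu_S$ on $\BB_{\{e\}}$ is $-s(e)/2$. Its eigenspace is spanned by the delta function, on which $\mf c$ acts by its trace on $\p_f\cong\p_e^*$.
\end{proof}

\section{The kernel of the radial parts map: classical pairs}\label{sec:classical}

In this section we prove Theorem~\ref{thm:kernel} when $\gt$ is classical.

\begin{proposition}\label{prop:classical}
If $\gt$ is a classical simple Lie algebra, then $J=0$.
\end{proposition}

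\begin{proof}
By Theorem~\ref{thm:BLNS}(2) we need only treat the four families below. In each, $\gt$ acts on $E=E_0\oplus E_1$, and $\p$ consists of the elements of $\gt$ that interchange $E_0$ and $E_1$.
\[
\begin{array}{llll}
\ty{AIII}: & \gt=\mf{sl}(E), & \dim E_0=r\le\dim E_1, & m=1;\\
\ty{BDI}: & \gt=\mf{so}(E), & E_0\perp E_1,\ \dim E_0=r<\dim E_1, & m=1;\\
\ty{CII}: & \gt=\mf{sp}(E), & E_0\perp E_1,\ \dim E_0=2r\le\dim E_1, & m=2;\\
\ty{DIII}: & \gt=\mf{so}(E), & E_0,E_1\text{ isotropic},\ r=\lfloor\frac12\dim E_0\rfloor, & m=2.
\end{array}
\]
We verify the hypothesis of Lemma~\ref{lem:symbols}(1). Let $X,Y$ be the universal commuting pair over the graded ring $B=\C[\p\times\p]/I$. For an even polynomial $u\in\C[x,y]$ without constant term, put $t(u)=\frac1m\tr(u(X,Y)|_{E_0})$. In suitable coordinates, $t(u)$ restricts to $\sum_{i=1}^r u(x_i,y_i)$ on $\h\times\h$.

\emph{Step 1: the $t(u)$ generate $B^G$.} Outside type $\ty{BDI}$, the first fundamental theorem shows that $B^G$ is generated by the traces of even words in $X,Y$ on $E_0$ and $E_1$. A cyclic shift turns a trace on $E_1$ into one on $E_0$. In type $\ty{BDI}$ we must also allow contractions that involve the volume form of one or both $E_i$, each at most once. As $\dim E_0\ne\dim E_1$, such a contraction joins two slots of the same volume form by an even word. This word is self-adjoint, because $X$ and $Y$ are skew and commute. So the contraction is zero.

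\emph{Step 2: the series}
\[
\chi_u(z)=\exp\Bigl(-\sum_{k\geq1}t(u^k)z^k/k\Bigr)=\det\bigl(1-z\,u(X,Y)|_{E_0}\bigr)^{1/m}
\]
\emph{is a polynomial of degree at most $r$.} This is clear if $m=1$. In type $\ty{CII}$, $u(X,Y)$ is self-adjoint for the symplectic form on $E_0$, and $\chi_u$ is a Pfaffian.

In type $\ty{DIII}$, suppose first that $u=vw$ with $v,w$ odd. Then $u(X,Y)|_{E_0}=AA'$ for two skew matrices $A,A'$. Here $\det(1-zAA')$ is the square of $\sum_K\pm z^{|K|/2}\,\mathrm{Pf}(A_K)\mathrm{Pf}(A'_K)$, the sum being over principal submatrices of even size, and the claim follows. Next suppose that the quadratic part of $u$ is a product $\ell_1\ell_2$ of independent linear forms. Every form of positive degree lies in $(\ell_1,\ell_2)$, so by successive approximation $u$ agrees with some such $vw$ to any prescribed order. As $B$ is graded, the claim holds for $u$. Such $u$ are Zariski dense, so it holds in general.

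\emph{Step 3.} Polarising the coefficient of $z^{r+1}$ in $\chi_u$ expresses any product $t(u_0)\cdots t(u_r)$ in terms of shorter products. So $B^G$ is spanned by the $t(u_1)\cdots t(u_k)$, where $\{u_1,\dots,u_k\}$ is a multiset of $k\le r$ monomials. The restriction of this product contains the monomial $\prod_i u_i(x_i,y_i)$, which occurs in no other such product of length at most $k$. Hence the restrictions are linearly independent.
\end{proof}

\section{The kernel of the radial parts map: types $\ty{EIII}$, $\ty{EVI}$ and $\ty{EVII}$}\label{sec:exceptional}

The exceptional spaces that are not robust are $\ty{EIII}$, $\ty{EVI}$, $\ty{EVII}$, $\ty{EIX}$ and $\ty{FII}$. Here we treat the first three, starting from a general restriction on minimal counterexamples.

\begin{lemma}\label{lem:minimal}
Let $\gt$ be semisimple. Suppose that $J\ne0$, but that $J(\p_b)=0$ for all semisimple $0\neq b\in\p$. Then there is a distinguished $e\in\NN$ such that:
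\begin{enumerate}
\item $s(e)\le d$, and if $s(e)=d$ then $\mf c$ acts on $\p_e$ with trace zero;
\item $\{e\}\times\p_e\subseteq\Ch\LL$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u\in J$ and let $b\ne0$ be semisimple. Apply Lemma~\ref{lem:slice} to an open neighbourhood $S=(t\neq0)$ of $b$ in $\p_b$, where $t$ is a suitable $G_b^\circ$-invariant. As $G_b^\circ$ is reductive, $u_S$ is the class of $t^{-k}P$ for some invariant $P\in\dd(\p_b)$. This operator kills $\C[\p]^G|_{\p_b}$, and hence also its algebraic extension $\C[\p_b]^{G_b^\circ}$. So $P\in\dd(\p_b)\tau(\g_b)$ and $u_S=0$. It follows that $\dd J$ is supported on $\NN$.

Thus each element of $J$ is killed by a power of $\m$. The Fourier automorphism of $\dd$ is a product of exponentials of multiples of $\ad q$ and $\ad\Delta$, so it preserves the ideal $J$. Hence each element of $J$ is also killed by a power of $(\Sym\p)^G_+$.

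Let $L$ be a simple quotient of $\dd J$, with support $\overline{G\cdot e}$. It is generated by $L^G$, which is the image of $J$. So $\Ch L$ lies in $\p\times\NN$ as well as in $\Ch\LL$. Since $\Ch L$ contains the conormal space $\{e\}\times\p_e$, the element $e$ is distinguished and (2) holds. Finally, $q$ and $\Delta$ are locally nilpotent on $L^G\ne0$. By $\mf{sl}_2$-theory, $\eu+d/2$ has a non-negative eigenvalue on $L^G$, and (1) follows from Lemma~\ref{lem:weight}.
\end{proof}

\begin{proposition}\label{prop:exceptional}
In types $\ty{EIII}$, $\ty{EVI}$ and $\ty{EVII}$ one has $J=0$.
\end{proposition}

\begin{proof}
The simple factors of a proper Levi subalgebra of $\mf e_6$ or $\mf e_7$ are classical, apart from $\mf e_6\subset\mf e_7$. So if $J\neq0$, and we take $\ty{EIII}$ first, Lemma~\ref{lem:minimal} applies. We must exclude each distinguished orbit with $s(e)\le d$. These are starred in Appendix~\ref{app:table}. Since $e$ is distinguished, $\mf c=\gt_e(0)$.

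\emph{$\ty{EIII}$, orbits $A_3$.} Here $e$ lies in a Levi subalgebra $\mf{so}_{10}\oplus\C z$ and $\mf c=\mf{so}_5\oplus\C z$. The space $\gt_e(3)$ is a sum of two spin modules for $\mf{so}_5$, on which $z$ acts by opposite nonzero scalars. One of them is $\p_e(3)$, and $z$ kills the rest of $\p_e$. This contradicts Lemma~\ref{lem:minimal}(1).

The other starred orbits are even. By Lemmas~\ref{lem:symbols}(2) and~\ref{lem:minimal}(2), it suffices to find $y$ satisfying \eqref{eq:rank}. If $\dim\p_e=r$ we take $y=0$. In each remaining case the number in brackets is $\dim\p_e-r$. The $v_j$ and $w_j$ denote weight vectors of irreducible $\mf{sl}_2$-modules, with $ev_j=v_{j+2}$ and $ew_j=w_{j+2}$, and $a$ denotes a non-isotropic vector.

\emph{$\ty{EIII}$, orbit $2A_2$} [6]. The element $e$ is principal in $\mf{sl}_3$, where $\mf e_6=\g_2\oplus\mf{sl}_3\oplus(\C^7\otimes\mf{sl}_3)$. So $\p_e=\C\oplus\C^7$ as a module for $\mf c=\g_2$, and a general orbit has dimension $6$.

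\emph{$\ty{EVII}$, orbit $A_4$} [1]. The $\mf c$-invariants in $\gt_e(4)$ lie in a Levi subalgebra of type $A_4$, so they span at most a line. As $\dim\p_e(4)=2$, we have $[\mf c,\p_e]\ne0$.

\emph{$\ty{EVII}$, orbits $(A_3+A_1)''$} [8]. The element $e$ is principal in $\mf{sp}_4\times\mf{sl}_2\subset\mf{so}_{12}\times\mf{sl}_2$, and $\mf c=\mf{so}_7$. The complement of $\mf{so}_{12}\times\mf{sl}_2$ is $\C^8\otimes\C^4\otimes\C^2$. Take $y=a\otimes(v_3\otimes w_{-1}-v_1\otimes w_1)$, so that $\dim[\mf c,y]=7$. The bracket of $y$ with $a\otimes v_3\otimes w_1\in\g_e(4)$ is a nonzero multiple of $v_3^2\in\mf{sp}_4$, which gives an eighth dimension.

\emph{$\ty{EVI}$, orbit $A_6$} [3]. The element $e$ is principal in the first factor of the maximal subalgebra $\g_2\times\mf{sl}_2$. The complement of this subalgebra is $(\C^{27}\otimes\C^3)\oplus(\C^7\otimes\C^5)$. So $\p_e(6)$ is the $5$-dimensional irreducible module for $\mf c=\mf{sl}_2$, and a general orbit has dimension $3$.

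\emph{$\ty{EVI}$, orbit $D_5$} [4]. The element $e$ is principal in $\mf{so}_9$, and $\mf c=\mf{so}_4$. The algebra $\mf e_7$ contains $\C^4\otimes\C^{16}$, and the spin module $\C^{16}$ has vectors $\sigma_4,\sigma_{10}$ of weights $4,10$ that are killed by $e$. Take $y=a\otimes\sigma_4$, so that $\dim[\mf c,y]=3$. In the usual weight basis $\sigma_{10}=(++++)$, while $\sigma_4$ is a combination of $(+-++)$ and $(++--)$. Both coefficients are nonzero, since $e$ sends each of these vectors to a nonzero multiple of $(++-+)$. So the bracket of $y$ with $a\otimes\sigma_{10}\in\g_e$ is a nonzero highest root vector of $\mf{so}_9$.

\emph{$\ty{EVI}$, orbit $E_6(a_3)$} [5]. Write $\mf e_7=\mf{so}_3\oplus\mf f_4\oplus(\C^3\otimes\C^{26})$. Then $e$ is principal in $\mf{sp}_6\times\mf{sl}_2\subset\mf f_4$, and
\[
\mf f_4=(\mf{sp}_6\times\mf{sl}_2)\oplus(\Lambda^3_0\C^6\otimes\C^2),\qquad \C^{26}=\Lambda^2_0\C^6\oplus(\C^6\otimes\C^2).
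\]
For the starred orbit, $\vt$ is the product of $\exp(\frac{\pi i}{2}\ad h)$ with the involution that is $-1$ on the two second summands. Put $\xi=v_5\otimes w_{-1}-v_3\otimes w_1$ and $y=e'+a\otimes\xi$, where $e'$ is the $\mf{sl}_2$-component of $e$. Then $[\g_e,y]$ contains five independent vectors:
\begin{itemize}
\item $[\mf{so}_3,y]=a^\perp\otimes\xi$ has dimension $2$.
\item Let $x\in\Lambda^3_0\C^6\otimes\C^2$ be the vector of weight $2$ killed by $e$. Then $[x,y]$ has the nonzero component $[x,e']$ in $\mf f_4(4)$.
\item For $\omega=v_5\wedge v_{-1}-v_3\wedge v_1$, the vector $[a\otimes\omega,y]$ has weight $8$ and a nonzero component along $(v_5\wedge v_3\wedge v_1)\otimes w_{-1}$.
\item $[a\otimes v_5\otimes w_1,y]$ is a nonzero multiple of $v_5^2\in\mf{sp}_6$, of weight $10$.
\end{itemize}

\emph{$\ty{EVI}$, orbit $A_4+A_2$} [7]. Write $\mf e_7=\mf{so}_8\oplus\bigoplus_{i=1}^3S^2_0V_i$, where the $V_i$ are the three $8$-dimensional modules. Then $e\in\mf{so}_8$ has Jordan type $(5,3)$ on each $V_i$. The algebra $\g_e$ is the part of $\gt_e$ in weights $0,4,8$, and has dimension $16$. A general $y\in(\mf{so}_8)_e(2)$ sends a generator of the long Jordan block to a generator of the short one, modulo the long block. So each $V_i$ is a cyclic $\C[e,y]$-module. The centraliser of $e$ and $y$ in $\mf{gl}(V_i)$ is therefore $\C[e,y]$, with dimensions $1,2,2,2,1$ in weights $0,2,4,6,8$. Its parts of weights $4$ and $8$ lie in $S_0^2V_i$. Hence $\dim\g_e\cap\g_y=9$ and $\dim[\g_e,y]=7$.

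\emph{$\ty{EVI}$, orbit $E_6(a_1)$} [1]. Write $\mf e_7=\mf{sl}_8\oplus\Lambda^4\C^8$, with $e$ principal in $\mf{sl}_8$, and take $y=e^3$. Identify $\Lambda^4\C^8$ with the cohomology of the Grassmannian, so that $e^k$ multiplies by the $k$th power sum of the Chern roots. The cokernel of $e$ is a quotient of $\C[c_2,c_3,c_4]$, on which $y$ acts as $3c_3$. The only relation of degree $6$ is $c_3^2+2c_2c_4-c_2^3$, so $yc_3\neq0$. Dually, $y$ does not kill $\gt_e(4)=\g_e(4)$.
\end{proof}

\section{The kernel of the radial parts map: types $\ty{FII}$ and $\ty{EIX}$}\label{sec:failure}

In this section we prove the following result. Together with Theorem~\ref{thm:BLNS}(2) and Propositions~\ref{prop:classical} and~\ref{prop:exceptional}, it completes the proof of Theorem~\ref{thm:kernel}.

\begin{proposition}\label{prop:failure}
In types $\ty{FII}$ and $\ty{EIX}$ there is a simple module $L\in\CC$ with $J\cdot L^G\neq0$.
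\end{proposition}

\begin{proof}[Proof in type $\ty{FII}$]
Here $\p=\C^{16}$ is the restriction to $Spin_9$ of a half-spin module for $Spin_{10}$. The pure spinors form an $11$-dimensional $Spin_{10}$-orbit on which $q$ vanishes. Since the spinor variety has index $8$, this orbit carries an invariant volume form of degree $8$. The form defines an invariant delta function $u$ in the local cohomology of $\C[\p]$ along the orbit, with $qu=0$ and $\eu\cdot u=(8-16)u$. The operator
\[
P=\Delta q-(\eu+2)(\eu+16)
\]
kills $\C[\p]^G=\C[q]$, but $Pu=48u$. We take for $L$ any simple quotient of $\dd u$.
\end{proof}

\subsection*{Type $\ty{EIX}$}

Let $V$ and $V'$ be $5$-dimensional, and write
\[
\mf e_8=\mf{sl}(V)\oplus\mf{sl}(V')\oplus(\Lambda^2V\otimes V')\oplus(V^*\otimes\Lambda^2V')\oplus(\Lambda^2V\otimes V')^*\oplus(V^*\otimes\Lambda^2V')^*.
\]
Let $\vt$ be conjugation by $\bigl(\diag(1,-1,1,-1,1),\ \diag(-1,-1,-1,-1,1)\bigr)$. Its trace is $0+8+2\cdot6+2\cdot2=24$, so it has type $\ty{EIX}$ and $d=112$.

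Let $e_0\in\p$ be the standard Jordan block in $\mf{sl}(V)$. It has type $A_4$, its orbit has dimension $90$, and $\mf c=\mf{sl}_4\oplus\C z$ with $z=\diag(1,1,1,1,-4)\in\mf{sl}(V')$. We call the eigenvalues of $z$ \emph{charges}. Under the $\mf{sl}_2$-triple of $e_0$, the module $V$ has highest weight $4$ and $\Lambda^2V$ has highest weights $2$ and $6$. This gives the following table, in which $\mathbf k_c$ is a $k$-dimensional irreducible $\mf c$-module of charge $c$, and $\mathbf k_{\pm c}$ is a dual pair.
\begin{equation}\label{eq:EIX}
\begin{array}{c|ccccc}
j&0&2&4&6&8\\ \hline
\p_{e_0}(j)&\mathbf 4_{\pm5}&\mathbf 1_0,\ \mathbf 1_{\pm4}&\mathbf 4_{\pm3}&\mathbf 1_0,\ \mathbf 1_{\pm4}&\\
\g_{e_0}(j)&\mf c&\mathbf 4_{\pm1}&\mathbf 1_0,\ \mathbf 6_{\pm2}&\mathbf 4_{\pm1}&\mathbf 1_0
\end{array}
\end{equation}
Let $S$ be the Slodowy slice at $e_0$ and put $Z=e_0+\mathbf 4_5\subset S$. Then $Z\smallsetminus\{e_0\}$ lies in a single orbit $\OO$, of type $A_4+A_1$ and dimension $94$. Set
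\[
\MM'=\dd/\bigl(\dd\tau(\g)+\dd\m+\dd(\eu+56)\bigr)\ \in\ \CC .
\]

\begin{lemma}\label{lem:local}
There is a surjection $\MM'_S\to\BB_Z$.
\end{lemma}

\begin{proof}
The module $\BB_Z$ is freely generated by the delta function $\beta$ over the polynomial ring in the coordinates of $Z$ and the normal derivatives. By \eqref{eq:EIX}, $\eu_S\beta=-46\beta$ and $\tau(z)\beta=-20\beta$. Let $\partial$ be the derivative in the direction with $j=2$ and charge $4$, and put $v=\partial^5\beta$. Then $\tau(\mf c)v=0$ and $\eu_Sv=-56v$. By Lemma~\ref{lem:slice}, it remains to show that $\m$ and $\FF$ kill $v$.

Grade $\BB_Z$ by the eigenvalues of $2\eu_S+\tau(z)$. The coordinates of $Z$ have degree $2-5<0$. A normal derivative of type $(j,c)$ has degree $c-j-2\le0$, and $\partial$ has degree $0$. So $v$ has the largest degree that occurs in $\BB_Z$, and it is killed by every operator of positive degree. In particular $\m v=0$.

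The module $\FF$ is the image of the kernel of the surjection from $\C[S]\otimes\g$ to the normal bundle of $S$. This kernel is a graded projective module with fibre $\g_{e_0}$ at $e_0$. So $\FF$ is generated by $\tau(\mf c)$ and homogeneous lifts of the elements of $\g_{e_0}(j)$ for $j>0$. The lift of an element of charge $c$ has degree $j+c$, which is positive by \eqref{eq:EIX}. Hence $\FF v=0$.
\end{proof}

The next two lemmas show that there is no obstruction to extending this local section.

\begin{lemma}\label{lem:branches}
The variety $\overline\OO\cap S$ is a union of $4$-dimensional irreducible $SL_4$-submodules $Z_i$ of $S$.
\end{lemma}

\begin{proof}
By transversality, each component has dimension $4$. It is stable under $SL_4$ and contains $e_0$. The fixed locus $S^{SL_4}$ is the Slodowy slice at $e_0$ for an involution of $\mf e_8^{SL_4}=\mf{so}_{10}$. The adjoint orbit of $e_0$ has codimension $4$ in the nilpotent cone of $\mf{so}_{10}$, so $\dim\NN\cap S^{SL_4}\le2$. Thus $SL_4$ acts nontrivially on each component. A point of $S$ consists of two vectors, two covectors and six scalars. If its $SL_4$-orbit is nontrivial and of dimension at most $4$, then the covectors vanish and the vectors are proportional, or vice versa. The closure of such an orbit is a translate of a $4$-dimensional submodule, and the lemma follows.
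\end{proof}

\begin{lemma}\label{lem:boundary}
If $e\in\NN\smallsetminus G\cdot e_0$ and $\dim G\cdot e<94$, then $s(e)>112$.
\end{lemma}

\begin{proof}
For distinguished $e$, see Appendix~\ref{app:table}. So assume that $e$ is not distinguished. By \cite{Dj}, the only such orbits of dimension greater than $84$ are $G\cdot e_0$ and an orbit of type $A_5$ and dimension $98$. Hence $\dim\p_e\geq28$.

Choose a semisimple $b\in\p_e$ with minimal centraliser, so that $e$ is distinguished in $\mf l=[\gt_b,\gt_b]\ne\gt$. The number
\[
\varepsilon=\dim\p-\sum_i(n_i+1)
\]
is unchanged when we replace $\gt$ by $\mf l$. Indeed, the complement of $\gt_b$ is a sum $\mf n\oplus\vt(\mf n)$ of $\mf l$-modules, and it contributes $\dim\mf n$ to both terms; the centre of $\gt_b$ also contributes equally to both.

From the Satake diagram, $\mf l$ has type $\ty{EVII}$, or has type $\ty{DI}_{3,11}$, or satisfies $\dim\mf l\cap\p\le28$. In the first case Appendix~\ref{app:table} gives $\varepsilon\le17$, as types $A_4$ and $A_5$ are excluded. Otherwise we use $\sum(n_i+1)\geq2\,\mathrm{rank}(\mf l\cap\p)$ to get $\varepsilon\le27$. Therefore $s(e)=112-\varepsilon+\dim\p_e>112$.
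\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:failure} in type $\ty{EIX}$]
Let $\iota\colon U=G\cdot S\to\p$ be the open inclusion, and let $N$ be the largest quotient of $\MM'|_U$ supported on $\overline\OO$. By holonomic duality, this construction commutes with smooth pull-back. So $N_S$ maps onto $\BB_Z$ by Lemma~\ref{lem:local}. By Lemma~\ref{lem:branches} and $SL_4$-equivariance, the composition factors of $N_S$ are among the $\BB_{Z_i}$ and $\BB_{\{e_0\}}$. There are no extensions between $\BB_{Z_i}$ and $\BB_{\{e_0\}}$, since $\dim Z_i>1$. Hence the quotient of $N$ by its largest submodule supported on $G\cdot e_0$ is nonzero, and has no composition factor supported there. We obtain a simple $L\in\CC$ with support $\overline\OO$ and a surjection $\MM'|_U\to L|_U$.

The image of $1$ is a nonzero invariant $u\in\iota_*\iota^*L$ with $\eu\cdot u=-56u$. The module $\iota_*\iota^*L/L$ is supported on $\overline\OO\smallsetminus U$. By Lemmas~\ref{lem:weight} and~\ref{lem:boundary}, the eigenvalues of $\eu$ on its invariants are less than $-56$. Thus $u\in L^G$.

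Let $x_i$ be coordinates on the summand $\mathbf 4_5$ of $S$, and let $y_i,y_i'$ be the dual coordinates on the two summands that are dual to it under $SL_4$. Consider
\[
Q=\det\bigl(x_i,\ \partial/\partial y_i,\ \partial/\partial y_i'\bigr)_{1\le i\le3}\ \in\ \dd(S).
\]
An $SL_4$-invariant on $S$ depends on the covectors only through their pairings with the two vectors. So $Q$ turns it into a combination of $3\times3$ minors of two vectors, which is zero. By Lemma~\ref{lem:slice}(2), the class of $Q$ lies in $\LL_S$. On the other hand, $L_S$ maps onto $\BB_Z$ and is generated by $u_S$, while $Q$ acts injectively on $\BB_Z$. Hence $Qu_S\ne0$.

So the map $\MM\to L$, $1\mapsto u$, is nonzero on $\LL$. Since $L$ is simple, $\LL$ maps onto $L$. Taking invariants gives $Ju=L^G\neq0$.
\end{proof}

\section{Density of orbital integrals: real pairs}\label{sec:real}

In this section we reduce density to a question about distributions on the nilpotent cone, and prove Theorem~\ref{thm:real}. Let $(\Gt,\vt)$ be defined over $\R$ and let $H$ be open in $\Gt^\vt(\R)$. The notation of Section~\ref{sec:background} refers to the complexification. We identify distributions with generalised functions by an invariant measure.

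We first record a form of Harish-Chandra descent. The slice representation at a closed orbit, in $\p(\R)$ or in $\Gt(\R)$, is the real symmetric space of the centraliser of a semisimple element of $\p$, or of $\{g\vt(g)^{-1}\}$, respectively \cite[\S7.2]{AG}.

\begin{lemma}\label{lem:descent}
{\rm(1)} Density passes from $H^\circ$ to $H$, and from $\p(\R)$ to $\R^k\times\p(\R)$.

{\rm(2)} Let $\Omega$ be a saturated open subset of $\p(\R)$ or $\Gt(\R)$. If density holds for the slice at each closed orbit in $\Omega$, then invariant distributions vanish on the negligible functions supported in $\Omega$.
\end{lemma}

\begin{proof}
(1) Summing an $H$-negligible function over representatives of $H/H^\circ$ gives an $H^\circ$-negligible function. For the product, each $\varphi(z,\cdot)$ is negligible if $\varphi$ is. After mollifying in $z$, an invariant distribution becomes a smooth family of invariant distributions on $\p(\R)$, and so kills $\varphi$.

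(2) Write $H$ for the acting group. By the real slice theorem \cite{Lu}, \cite[\S2.3]{AG}, a closed orbit $H\cdot x$ has a saturated neighbourhood $H\times_{H_x}U$ with $U$ open and saturated in the slice. Using an invariant partition of unity, we may assume that $\varphi$ is supported there. Lift $\varphi$ to a test function on $H\times U$ and integrate over $H$. The result $\varphi'$ has the same orbital integrals as $\varphi$, up to normalisation. Frobenius descent gives a bijection $T\mapsto T'$ of invariant distributions with $T(\varphi)=T'(\varphi')$. After an invariant cut-off, $T'$ extends to the whole slice, and so $T'(\varphi')=0$.
\end{proof}

Now assume that $\gt$ is semisimple, that $\p\neq0$ and that $H$ is connected. Let $\EE$ be the $R$-module of invariant distributions on $\p(\R)$ that are killed by a power of $\m$. Let $\EE_0\subseteq\EE$ consist of those that vanish on all negligible functions. An operator in $\dd^G$ acts on the orbital integrals of a function by differentiation, so it preserves negligibility. Thus $\EE_0$ is a submodule.

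\begin{lemma}\label{lem:E}
The operator $\eu$ is locally finite on $\EE$, with real eigenvalues at most $0$, and the elements of $\EE$ are tempered. A distribution on a ball around $0$ that is killed by $\t(\g)$ and by a power of $\m$ extends uniquely to an element of $\EE$.
\end{lemma}

\begin{proof}
Any such distribution generates a $\dd$-module in $\CC$, so the claim about $\eu$ follows from Lemma~\ref{lem:weight}. An $\eu$-finite distribution on a ball extends uniquely, by dilation, to an $\eu$-finite distribution on $\p(\R)$. This extension is tempered and satisfies the same homogeneous equations.
\end{proof}

\begin{proposition}\label{prop:cone}
Suppose that density holds for the slices at all nonzero closed orbits in $\p(\R)$. Then:
\begin{enumerate}
\item if $\EE_0=\EE$, then density holds for $\p(\R)$;
\item $q^m\EE\subseteq\EE_0$ for $m>d/2$.
\end{enumerate}
\end{proposition}

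\begin{proof}
Let $\varphi$ be negligible and supported in an open ball $B$ around $0$. Let $\pi\colon\p(\R)\to\R^r$ be given by real homogeneous generators of $\m$. Choose $\psi\in C_c^\infty(\R^r)$ equal to $1$ near $0$, and put $\psi_\epsilon=\psi(\pi/\epsilon)$. For any invariant distribution $T$, Lemma~\ref{lem:descent}(2) gives
\begin{equation}\label{eq:cutoff}
T(\varphi)=T(\psi_\epsilon\varphi)\qquad\text{for all }\epsilon>0.
\end{equation}
Let $F$ be the Fr\'echet space of smooth functions supported in $\overline B$. If $T$ has order $k$ near $\overline B$, then
\begin{equation}\label{eq:estimate}
T(\psi_\epsilon\varphi')=O(\epsilon^{n-k})\qquad\text{for }\varphi'\in\m^nF.
\end{equation}

(1) We use the comparison theorem of Kashiwara and Schapira \cite[\S\S5--6]{KS}. For a regular holonomic module, the solution complex with values in the smooth functions that are flat outside $B$ agrees with the solution complex with values in the analytic functions on $B$, extended by zero. The latter is constructible with compact support, so has finite dimensional cohomology. Applied to the dual of $\MM/\MM\m^n$, this shows that $F_n=\tau(\g)F+\m^nF$ has finite codimension in $F$. Being the image of a Fr\'echet space, $F_n$ is closed.

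Since $C_c^\infty(B)$ is dense in $F$, Lemma~\ref{lem:E} shows that every functional on $F/F_n$ comes from $\EE=\EE_0$. Hence $\varphi\in F_n$ for all $n$. As $\psi_\epsilon T$ kills $\tau(\g)F$, equations \eqref{eq:cutoff} and \eqref{eq:estimate} give $T(\varphi)=0$.

(2) Applying \eqref{eq:cutoff} and \eqref{eq:estimate} to $q^{k+1}e^{itq/2}\varphi$ shows that
\begin{equation}\label{eq:poly}
t\mapsto T(e^{itq/2}\varphi)\quad\text{is a polynomial, for every invariant }T.
\end{equation}
Our $\mf{sl}_2$-triple integrates to the Weil representation $\omega$ of the double cover of $SL_2(\R)$ on the Schwartz space of $\p(\R)$. It commutes with $H$, and the upper unipotent matrix $n(t)$ acts by $e^{itq/2}$. Fix $T\in\EE$ and put $\Phi(g)=T(\omega(g)\varphi)$ for $g=(g_{ij})$ near $1$. This is a smooth function.

If $c=g_{21}>0$, then
\[
g=n(g_{11}/c)\,\diag(c^{-1},c)\,w\,n(g_{22}/c),
\]
where $w$ is the Weyl element. By Lemma~\ref{lem:E}, $T$ lies in a finite dimensional module for the connected upper triangular group, with real weights. Apply \eqref{eq:poly} to the Fourier transforms of a basis of this module. We find that, for $c>0$, the function $\Phi$ is a finite sum
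\[
\sum_{a,l}c^a(\log c)^l\,\Phi_{a,l},\qquad 0\le a<1,\quad l\ge0,\quad \Phi_{a,l}\in\C[SL_2][c^{-1}].
\]
In the local coordinates $g_{11},g_{12},c$, each $\Phi_{a,l}$ is a Laurent polynomial in $c$. Since $\Phi$ is smooth up to $c=0$, only $\Phi_{0,0}$ can be nonzero, and it has no pole along the irreducible divisor $c=0$. So $\Phi$ agrees with an element of $\C[SL_2]$ for $c>0$.

On this region, $\Phi$ therefore generates a finite dimensional module for the left regular action of $\mf{sl}_2$. This module is a quotient of $U(\mf{sl}_2)T$, so its weights are at most $d/2$ by Lemma~\ref{lem:E}. Hence it is killed by $q^m$. Letting $g\to1$ gives $(q^mT)(\varphi)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
An irreducible space is robust if and only if its restricted root system is reduced and the multiplicities are either all at most $2$ or all even; see \cite[Appendix~B]{BLNS}. The restricted roots of a slice form a subsystem with the same multiplicities, so slices of robust pairs are robust. By Lemma~\ref{lem:descent} and induction on $d$, we may therefore assume that Proposition~\ref{prop:cone} applies. The $R$-module $\EE/\EE_0$ is killed by $q^m\neq0$. As $R$ is simple, $\EE=\EE_0$ and density holds.
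\end{proof}

\begin{example}\label{ex:real}
For the pair $(SL_3(\R),GL_2^+(\R))$ we have $J=0$, and $q$ is the natural pairing on $\R^2\oplus(\R^2)^*$, up to a scalar. The regular orbits are the sets $q=t\neq0$, and their measures are $GL_2(\R)$-invariant. The set $\{(x,y):q=0,\ x\ne0,\ y\ne0\}$ has two components, which are exchanged by a reflection. The Leray measure of either component is locally finite and invariant under $GL_2^+(\R)$, but not under $GL_2(\R)$. So density fails.
\end{example}

\section{Density of orbital integrals: complex pairs}\label{sec:complex}

We now regard a complex pair as a real one, with $\gt$ semisimple. In this section $\dd$, $q$, $\m$ and $R$ keep their holomorphic meaning, and a bar denotes complex conjugation. Thus $\EE$ consists of the invariant distributions killed by powers of $\m$ and $\overline\m$, and the quadratic form of Section~\ref{sec:real} is $q+\overline q$.

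Let $\Db$ be the sheaf of distributions on $\p$. Kashiwara \cite{Ka} proves that, for a regular holonomic analytic module $M$, the sheaves $\mathcal{E}xt^j_{\dd}(M,\Db)$ vanish for $j>0$. Moreover, $\mathcal{H}om_{\dd}(M,\Db)$ is the regular holonomic $\overline\dd$-module whose de Rham complex is the solution complex of $M$. A local system with finite monodromy is isomorphic to its conjugate dual. By the Riemann--Hilbert correspondence, it follows that
\begin{equation}\label{eq:conj}
\mathcal{H}om_{\dd}(L^{\mathrm{an}},\Db)\ \cong\ \overline{L^{\mathrm{an}}}\qquad\text{for every simple }L\in\CC .
\end{equation}

\begin{proposition}\label{prop:divide}
If $J=0$, then $q\,\EE=\EE$.
\end{proposition}

\begin{proof}
For $M\in\CC$, let $\Theta(M)$ be the space of $\dd$-linear maps from $M$ to the stalk $\Db_0$ whose image is killed by $\overline{\tau(\g)}$. A maximal compact subgroup of $G$ acts on $\mathrm{Hom}_{\dd}(M,\Db_0)$. Since $M$ is equivariant, the differential of this action is $\overline\tau$, so $\Theta(M)$ is the space of invariants. By Kashiwara's theorem and averaging, $\Theta$ is exact.

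We claim that $\Theta(M)=0$ if $M^G=0$. We may take $M=L$ simple. By \eqref{eq:conj}, we must show that no nonzero germ in $L^{\mathrm{an}}_0$ is killed by $\tau(\g)$. Any germ comes from a finitely generated $G$-stable $\C[\p]$-submodule $N\subset L$. Let $\mf n$ be the maximal ideal of $0\in\p$. By Krull's theorem, a nonzero germ has nonzero image in some $N/\mf n^kN$. This module has no invariants, which proves the claim.

Let $q=p_1,p_2,\dots,p_r$ be homogeneous generators of $\C[\p]^G$, and let $T\in\EE$ be killed by each $p_i^n$. Right multiplication by $q$ defines a map
\[
\mu\colon\MM/\MM(p_1^n,p_2^n,\dots,p_r^n)\longrightarrow\MM/\MM(p_1^{n+1},p_2^n,\dots,p_r^n).
\]
Since $R=A_\kappa$ is free over $\C[\p]^G$, the map $\mu$ is injective on invariants. So $\Theta(\ker\mu)=0$ and $\Theta(\mu)$ is surjective. In other words, $T=qT'$ for an invariant germ $T'$ killed by a power of $\m$. This germ has finite order and is supported on $\NN$, so it is also killed by a power of $\overline\m$. By Lemma~\ref{lem:E}, it extends to an element of $\EE$ with $qT'=T$.
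\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
Assume (3). A subalgebra of maximal rank has a factor $\mf f_4$ or $\mf e_8$ only when this is a factor of $\gt$, so (3) is inherited by all slices. By Lemma~\ref{lem:descent} and induction, it suffices to prove that $\EE=\EE_0$ under the hypothesis of Proposition~\ref{prop:cone}. The annihilator of $\EE/\EE_0$ contains $(q+\overline q)^m$ for some $m$. It is stable under the adjoint action of the holomorphic Euler operator, so it contains $q^m$. By Theorem~\ref{thm:kernel} and Proposition~\ref{prop:divide}, $\EE=q^m\EE\subseteq\EE_0$. This proves (1) and (2).

Conversely, let $\p$ have type $\ty{FII}$ or $\ty{EIX}$. By Proposition~\ref{prop:failure} there are a simple $L\in\CC$, an element $u\in L^G$ and an operator $P\in\ker(\rad)$ with $Pu\ne0$. Under \eqref{eq:conj}, the section $\overline u$ gives an embedding $\phi$ of $L$ in the distributions on $\p$, whose image is killed by $\overline{\tau(\g)}$. So $T=\phi(u)$ is an invariant distribution supported on $\NN$, and $PT\neq0$.

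By Theorem~\ref{thm:BLNS}(3), $P$ kills every regular orbital integral. Thus $P^t\varphi$ is negligible for each test function $\varphi$, where $P^t$ is the transpose, while $T(P^t\varphi)\ne0$ for some $\varphi$. So (1) fails. If there are further factors, we tensor $T$ with the delta function at their origin. Since $T$ is supported on $\NN$, we may choose $\varphi$ supported in any saturated neighbourhood of $0$. The slice at $1\in\Gt$ then carries $T$ and $P^t\varphi$ to a counterexample to (2).
\end{proof}

\appendix

\section{Tables of distinguished orbits}\label{app:table}

The distinguished orbits are those whose reductive centraliser is compact in Djokovi\'c's classification \cite{Dj}; they are extracted in \cite{PT}. That classification gives $h$, and $j$ occurs among the $n_i$ with multiplicity $\dim\p(j)-\dim\g(j+2)$. The columns below give the type of $e$ in $\gt$, the number of orbits, the $n_i$ (with multiplicities as exponents) and $s(e)$. Where the $n_i$ are omitted, $e$ is even and we use $s(e)\ge4\dim\p_e$. A star marks the cases with $s(e)\le d$. For $\ty{EIX}$ we list only the orbits of dimension less than $94$.

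{\small
\[
\begin{array}[t]{|l|c|l|l|}\hline
\multicolumn{4}{|c|}{\ty{EIII}:\ d=32,\ r=2}\\ \hline
2A_1&2&1^8\,2^8&56\\
A_2+A_1&2&1^4\,2^2\,3^3&35\\
2A_2&1&2^8&32^*\\
A_3&2&2\;3^4\,6&32^*\\
A_4&1&2\;6&12^*\\ \hline\hline
\multicolumn{4}{|c|}{\ty{EVII}:\ d=54,\ r=3}\\ \hline
(3A_1)''&2&2^{27}&108\\
A_2+A_1&2&1^8\,2^4\,3^4&60\\
(A_3+A_1)''&2&2^2\,4^8\,6&64\\
(A_3+A_1)''&2&2^{10}\,6&48^*\\
A_4&1&2\;4^2\,6&24^*\\
A_5''&2&2\;6\;10&24^*\\ \hline\hline
\multicolumn{4}{|c|}{\ty{EIX}:\ d=112,\ r=4}\\ \hline
A_2&1&&\ge220\\
D_4(a_1)&2&&\ge116\\
D_4&1&2\;6^{26}\,10&224\\
A_3+A_2&1&1^4\,2^4\,3^8\,4^2\,5^4\,6&116\\
A_4&1&2^{11}\,6^{11}&132\\ \hline
\end{array}
\]
\[
\begin{array}[t]{|l|c|l|l|}\hline
\multicolumn{4}{|c|}{\ty{EVI}:\ d=64,\ r=4}\\ \hline
A_2&1&&\ge124\\
2A_2&1&&\ge88\\
D_4(a_1)&2&&\ge68\\
D_4&1&2\;6^{14}\,10&128\\
A_3+A_2&1&1^2\,2^4\,3^4\,4^2\,5^2\,6&76\\
A_4&1&2^7\,6^7&84\\
A_4+A_1&1&1^2\,2^2\,3^2\,4^2\,5^2\,6\;7&67\\
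D_5(a_1)&1&1^2\,2^2\,5^2\,6^2\,7^2\,10&74\\
A_4+A_2&1&2^6\,6^5&64^*\\
E_6(a_3)&1&2^3\,6^4\,10^2&68\\
E_6(a_3)&1&2^2\,4^4\,6\;8\;10&62^*\\
D_5&1&2\;6\;10^5\,14&88\\
D_5&1&2\;4^4\,6\;10\;14&64^*\\
A_6&1&2\;6^5\,10&56^*\\
E_6(a_1)&1&2\;6\;10^2\,14&52^*\\
E_6&1&2\;10\;14\;22&56^*\\ \hline
\end{array}
\]}

\end{document}
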